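# Stiffness without moment assumptions: rigidity on tori and its failure on semisimple homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rigidity theorems for random walks on tori and homogeneous spaces are known when the step distribution has a finite first moment. We study what happens without this assumption. For groups of toral automorphisms with semisimple Zariski closure, every stationary measure of every generating step distribution is invariant. This settles Furstenberg's stiffness problem for $\mathrm{SL}_d(\mathbb Z)$ in full. On an irreducible lattice quotient of a semisimple Lie group without compact factors, the corresponding statement fails for every countable Zariski dense subgroup. It also fails for an affine action on the two-torus. Finally, for equidistribution and for non-escape of mass, the first moment cannot be replaced by any sublinear moment.

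## 1. Introduction

Let a countable group $\Gamma$ act on a space $X$, and let $\mu$ be a probability measure whose support generates $\Gamma$ as a group. A finite measure $\nu$ on $X$ is *$\mu$-stationary* if $\nu=\mu*\nu:=\sum_g\mu(g)\,g\nu$. A stationary probability measure is *ergodic* if it is extremal among stationary probability measures. The action is *$\mu$-stiff* if every stationary probability measure is $\Gamma$-invariant.

### Previous results

Furstenberg [F] introduced stiffness. He proved that the action of $\mathrm{SL}_d(\mathbb Z)$ on $\mathbb T^d$ is $\mu$-stiff for certain specially constructed $\mu$, and proposed that this holds for every generating $\mu$. The subsequent general results all restrict the tail of $\mu$.

* Bourgain, Furman, Lindenstrauss and Mozes [BFLM] proved stiffness and equidistribution on $\mathbb T^d$ for strongly irreducible proximal groups. They assume a finite exponential moment: $\sum\mu(g)\|g\|^\varepsilon<\infty$ for some $\varepsilon>0$. He and de Saxcé [HS] extended the equidistribution theorem to all groups with semisimple Zariski closure, under the same moment assumption.
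* Benoist and Quint [BQ1, BQ2] proved stiffness and equidistribution on finite-volume homogeneous spaces for compactly supported $\mu$, when the Zariski closure of $\operatorname{Ad}\Gamma$ is connected and semisimple without compact factors. This includes affine actions on tori; see also [HLL]. They asked for the assumption on $\mu$ to be weakened [BQ3, Question 2].
* The best results in this direction assume a finite first moment, $\int\log\|\operatorname{Ad}g\|\,d\mu(g)<\infty$. Under this assumption Eskin and Lindenstrauss [EL] classified the stationary measures. Bénard and de Saxcé [BS] then proved Cesàro equidistribution and extended the non-escape of mass theorem of Eskin and Margulis [EM].

To my knowledge, it was open whether these theorems hold for arbitrary $\mu$.

### New results

For toral automorphisms, stiffness needs no moment assumption.

**Theorem A.** *Let $\mu$ be any probability measure on $\mathrm{GL}_d(\mathbb Z)$, and let $\Gamma$ be the group generated by its support. Assume that the Zariski closure of $\Gamma$ is semisimple. It may be disconnected and may have compact factors. Then every $\mu$-stationary probability measure $\nu$ on $\mathbb T^d$ is $\Gamma$-invariant.*

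*If no nonzero vector of $\mathbb R^d$ has a bounded $\Gamma$-orbit, then $\nu$ is a countable convex combination of Haar measures of torsion translates of subtori. If in addition $\Gamma$ is strongly irreducible on $\mathbb Q^d$, then $\nu$ is a convex combination of Haar measure and uniform measures on finite orbits.*

All these hypotheses hold when $d\ge2$ and $\Gamma$ is Zariski dense in $\mathrm{SL}_d$. On semisimple homogeneous spaces the answer is the opposite.

**Theorem B.** *Let $G\neq\{e\}$ be a connected semisimple Lie group with finite centre and no compact factors. Let $\Lambda$ be an irreducible lattice, $X=G/\Lambda$, and $\Gamma<G$ a countable subgroup with $\operatorname{Ad}\Gamma$ Zariski dense in $\operatorname{Ad}G$. Let $\mu_0$ be any probability measure whose support generates $\Gamma$.*

*There is a symmetric probability measure $\mu_1$ on $\Gamma$, of finite entropy, such that for every $0<\theta<1$ the measure $\mu=(1-\theta)\mu_0+\theta\mu_1$ has the following properties.*

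1. *There are continuum many pairwise singular ergodic $\mu$-stationary probability measures on $X$, each non-atomic and singular to every $\Gamma$-invariant probability measure.*
2. *If $X$ is not compact, there is $x\in X$ with $(\mu^{*n}*\delta_x)(K)\to0$ for every compact $K\subset X$.*

Put $\alpha=(1+\sqrt5)/2$. Theorem A does not extend to affine maps.

**Theorem C.** *Let $\Gamma$ be the group of maps $x\mapsto gx+\alpha v$ of $\mathbb T^2$, with $g\in\mathrm{SL}_2(\mathbb Z)$ and $v\in\mathbb Z^2$. Some symmetric, fully supported probability measure of finite entropy on $\Gamma$ has a non-atomic stationary probability measure that is singular to every invariant probability measure.*

The next theorem shows that the moment assumption of [BS] is optimal. Consider two cases.

* **(i)** $\Gamma=\mathrm{SL}_2(\mathbb Z)$, $M=\mathbb T^2$, $x=(\alpha,0)$, $z=0$, and $|g|=\log\|g\|$.
* **(ii)** $\Gamma=\mathrm{SL}_2(\mathbb Z[1/2])$, $M$ is the one-point compactification of $\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z)$, $x$ is the lattice $\mathbb Z^2$, $z=\infty$, and $|g|=\log\|g\|+\log\operatorname{den}(g)$.

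Here $\|g\|$ is the Euclidean operator norm and $\operatorname{den}(g)$ is the least common denominator of the entries of $g$.

**Theorem D.** *Let $\varphi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\varphi(t)/t\to0$ as $t\to\infty$. In either case, let $\mathcal M_\varphi$ be the complete metric space of symmetric probability measures in the weighted space $\ell^1(\Gamma,\,1+\varphi(|g|))$. A Baire generic $\mu\in\mathcal M_\varphi$ has full support and satisfies*
$$\frac1N\sum_{n=1}^N\mu^{*n}*\delta_x\longrightarrow\delta_z\quad\text{along a subsequence of }N.$$

With a finite first moment, these averages converge to Haar measure in case (i) and lose no mass in case (ii) [BS]. I do not determine the optimal moment condition for *stiffness* in the settings of Theorems B and C.

### Method and credit

The starting point is the method of Alpeev [A]. One adds to a given measure a hierarchy of rare steps, each designed to act in a prescribed way on all short words in the more frequent steps. One then decomposes the random product at a rare step. Since the perturbation is small, the method combines with Baire category.

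Such constructions go back to Kaimanovich and Vershik [KV]. Control of the words on both sides of a record step comes from [FHTV] and [EK]. Proposition 4.1 below is a version, for arbitrary compact spaces and families of points, of a criterion proved by Cascioli, Gilabert Vio and Silva for spaces of subgroups [CGS, Theorem A].

The construction needs elements that collapse many translates $wx$ of a point into a small ball. The new observation behind Theorem B is that mixing of all orders provides such elements, even though the action preserves volume.

Theorem A comes from the obstruction to this construction. Every stationary measure satisfies an averaged form of the collapsing condition (Lemma 2.2). On a torus, all the translates $gwx$ are encoded by one point of a larger finite-dimensional torus. There we can average over $w$ with an auxiliary measure of our choice, and the tail of $\mu$ plays no role.

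## 2. Three standard lemmas

Throughout, $h_1,h_2,\dots$ are independent with law $\mu$, and $Z_n=h_1\cdots h_n$, with $Z_0=e$. We write $\Gamma^+$ for the semigroup generated by $\operatorname{supp}\mu$. Convergence of measures on compact spaces is weak-$*$ convergence.

**Lemma 2.1.** *Let $\operatorname{supp}\mu$ generate $\Gamma$.*

*(a) A finite stationary measure on a countable $\Gamma$-set is invariant and is carried by finite orbits.*

*(b) A finite stationary measure for an isometric action on a compact metric space is invariant.*

*Proof.* (a) For a nonzero stationary measure, the atoms of maximal mass form a finite set. By stationarity, $g^{-1}$ maps this set into itself for each $g\in\operatorname{supp}\mu$. So it is invariant. Remove it and repeat.

(b) Let $H$ be the closure of the image of $\Gamma$ in the compact isometry group. For a real continuous $f$, the function $\psi(k)=\int f(kx)\,d\nu(x)$ is continuous on $H$ and satisfies $\psi(k)=\sum_g\mu(g)\psi(kg)$. The set where $\psi$ is maximal is closed and stable under right multiplication by $\Gamma^+$. A closed subsemigroup of a compact group is a group, so the image of $\Gamma^+$ is dense in $H$. Hence $\psi$ is constant. ∎

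The next lemma is the classical martingale argument of Furstenberg and of Guivarc'h and Raugi [GR].

**Lemma 2.2.** *If $\nu$ is a $\mu$-stationary probability measure on a compact metric $\Gamma$-space, then $\mu^{*n}*(w\nu)\to\nu$ for every $w\in\Gamma^+$.*

*Proof.* For a real continuous $f$, put $\psi(g)=\int f\,d(g\nu)$. Then $\psi(Z_n)$ is a bounded martingale. Choose $k$ with $\mu^{*k}(w)>0$. We have
$$\mu^{*k}(w)\,\mathbb E|\psi(Z_nw)-\psi(Z_n)|^2\le\mathbb E|\psi(Z_{n+k})-\psi(Z_n)|^2\to0.$$
Since $\mathbb E\psi(Z_n)=\psi(e)$, it follows that $\mathbb E\psi(Z_nw)\to\psi(e)$. ∎

**Lemma 2.3.** *Every Zariski dense subset $S$ of a connected semisimple complex algebraic group $\mathbf G$ has a finite subset that generates a Zariski dense subgroup.*

*Proof.* Choose a finite $F\subset S$ for which the Zariski closure of $\langle F\rangle$ has maximal dimension. Its identity component $\mathbf H$ does not change when finitely many elements of $S$ are added to $F$. Thus $S$ normalizes $\mathbf H$, so $\mathbf H$ is normal in $\mathbf G$. Moreover, the image of $\langle S\rangle$ in $\mathbf G/\mathbf H$ is locally finite, hence virtually abelian by the Jordan–Schur theorem. This image is Zariski dense in the connected semisimple group $\mathbf G/\mathbf H$, which must therefore be trivial. ∎

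## 3. Proof of Theorem A

We use the following result about finitely supported measures.

**Theorem 3.1** (He–de Saxcé). *Let $\lambda$ be a finitely supported probability measure on $\mathrm{GL}_D(\mathbb Z)$ whose support generates a group $\Delta$ with connected semisimple Zariski closure. Let $V_0\subset\mathbb R^D$ be the space of vectors with bounded $\Delta$-orbit. For a nonzero integral linear form $a$, put*
$$W_a=\{v\in\mathbb R^D:\ a(wv)=0\text{ for all }w\in\Delta\}.$$
*If $y\notin\mathbb Q^D+V_0+W_a$, then $\sum_w\lambda^{*n}(w)e^{2\pi i a(wy)}\to0$.*

This is the qualitative content of [HS, Theorem 1.1]. Indeed, suppose the sum has modulus at least $t>0$ for infinitely many $n$. That theorem then places $y$, modulo $\mathbb Z^D$, arbitrarily close to the set of points $p/q+v+u$ with $p\in\mathbb Z^D$, $v\in V_0$, $u\in W_a$ and $|q|,\|v\|\le C(\lambda,a,t)$. This set is compact in the torus, so it contains $y$.

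If $\Gamma$ is finite, Theorem A follows from Lemma 2.1(b). Assume that $\Gamma$ is infinite, and let $\mathbf G$ be its Zariski closure.

**Step 0. An auxiliary measure.** A Zariski closed subsemigroup of $\mathrm{GL}_d$ is a group. So $\Gamma^+$ is Zariski dense in $\mathbf G$, and $\Gamma^+\cap\mathbf G^\circ$ is Zariski dense in $\mathbf G^\circ$. By Lemma 2.3, there is a finitely supported probability measure $\lambda$ on $\Gamma^+$ whose support generates a group $\Delta$ with Zariski closure $\mathbf G^\circ$.

Let $B\subset\mathbb R^d$ be the space of vectors with bounded $\Delta$-orbit. The group $\Delta$ preserves $B$ and a positive definite form on it. By Zariski density, so does the finite-index subgroup $\Gamma\cap\mathbf G^\circ$ of $\Gamma$. Hence $B$ is also the space of vectors with bounded $\Gamma$-orbit. Fix a $\Gamma$-invariant Euclidean norm on $B$, and let $B_q$ be its closed ball of radius $q$.

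**Step 1. A larger torus with two commuting actions.** Let $\mathcal R\subset M_d(\mathbb Z)$ be the $\mathbb Z$-span of $\Gamma$. It is a ring and a free abelian group of finite rank. Put
$$E=\mathcal R\otimes_{\mathbb Z}\mathbb R^d,\qquad E_{\mathbb Q}=\mathcal R\otimes\mathbb Q^d,\qquad E_{\mathbb Z}=\mathcal R\otimes\mathbb Z^d,\qquad Y=E/E_{\mathbb Z}.$$
For $g,w\in\Gamma$ define linear maps by
$$L_g(b\otimes v)=gb\otimes v,\qquad R_w(b\otimes v)=b\otimes wv,$$
$$\pi(b\otimes v)=bv,\qquad\iota(v)=1\otimes v.$$
They are integral, so they induce maps of tori, denoted by the same letters. The actions $L$ and $R$ commute, and
$$\pi L_g=g\pi,\qquad\pi R_wL_g\iota=gw.\tag{3.1}$$

The representation $R$ is a direct sum of copies of $\mathbb R^d$. So Theorem 3.1 applies to the image of $\lambda$ under $R$, with $V_0=\widetilde B:=\mathcal R\otimes B$. The space $\widetilde B$ is invariant under $L$ and $R$, and $\pi(\widetilde B)\subset B$.

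Let $\nu$ be $\mu$-stationary on $\mathbb T^d$, and let $\sigma$ be a limit point of
$$\frac1N\sum_{n=1}^N\sum_g\mu^{*n}(g)\,L_g\iota\nu.$$
Then $\sigma$ is $\mu$-stationary for the action $L$. By (3.1) and Lemma 2.2,
$$\pi R_w\sigma=\nu\qquad\text{for every }w\in\Gamma^+.$$
Writing $*_R$ for convolution through the action $R$, we conclude that
$$\pi(\lambda^{*n}*_R\sigma)=\nu\qquad\text{for all }n\ge1.\tag{3.2}$$

**Step 2. An $L$-invariant decomposition of $\sigma$.** Put $P=E_{\mathbb Q}+\widetilde B$. Call a rational $R(\Delta)$-invariant subspace $W\subset E$ *admissible* for $y\in Y$ if the lifts of $y$ lie in $P+W$. The space $E$ is admissible.

If $W_1$ and $W_2$ are admissible, so is $W_1\cap W_2$. To see this, use complete reducibility to write
$$E=(W_1\cap W_2)\oplus W_1'\oplus W_2'\oplus W_3,\qquad W_i=(W_1\cap W_2)\oplus W_i',$$
with all summands rational and $R(\Delta)$-invariant. The projections onto the summands are rational and commute with $R(\Delta)$, so they preserve $P$. Admissibility of $W_1$ and $W_2$ then shows that the last three components of a lift of $y$ lie in $P$, as required.

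Thus $y$ has a smallest admissible subspace $W(y)$. There are countably many rational subspaces, and each set $P+W$ is $\sigma$-compact, so $y\mapsto W(y)$ is Borel. Since $L_g$ preserves $P$ and commutes with $R$,
$$W(L_gy)=L_gW(y).$$
The law of $W(y)$ under $\sigma$ is therefore a stationary measure on a countable set. By Lemma 2.1(a), $W(y)$ has a finite $L(\Gamma)$-orbit for $\sigma$-almost every $y$.

For $q\ge1$, let $Y_q$ be the set of $y\in Y$ that have a lift $p+v+u$ with
$$p\in\tfrac1{q!}E_{\mathbb Z},\qquad u\in W(y),\qquad v\in\widetilde B,\qquad\sup_{w\in\Delta}\|\pi R_wv\|\le q.$$
Put $Y_0=\varnothing$. These Borel sets increase to $Y$. They are $L(\Gamma)$-invariant, because $\pi R_wL_gv=g\pi R_wv$ and $\Gamma$ acts isometrically on $B$.

Let $\sigma_{W,q}$ be the restriction of $\sigma$ to $\{y\in Y_q\setminus Y_{q-1}:W(y)=W\}$. For each finite $L(\Gamma)$-orbit $\mathcal O$ of subspaces, $\sum_{W\in\mathcal O}\sigma_{W,q}$ is the restriction of $\sigma$ to an invariant set, so it is $\mu$-stationary for $L$. The sum of these measures over all $(\mathcal O,q)$ is $\sigma$.

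**Step 3. Averaging in the second action.** Pass to a subsequence of $n$ along which $\lambda^{*n}*_R\sigma_{W,q}$ converges for every $(W,q)$. Call the limit $\bar\sigma_{W,q}$, and put
$$\nu_{W,q}=\pi\bar\sigma_{W,q},\qquad\nu_{\mathcal O,q}=\sum_{W\in\mathcal O}\nu_{W,q}.$$
The masses of the pieces are summable and do not depend on $n$. Hence (3.2) gives
$$\nu=\sum_{\mathcal O,q}\nu_{\mathcal O,q}.\tag{3.3}$$
Each $\nu_{\mathcal O,q}$ is $\mu$-stationary, since $L$ commutes with $R$ and $\pi L_g=g\pi$.

For a rational subspace $U$, write $T_U$ for the corresponding subtorus. Let $a$ be an integral linear form on $E$ that does not vanish on $W$. The space $W_a$ is rational, $R(\Delta)$-invariant and contained in $\ker a$. So it does not contain $W$, and it is not admissible for any $y$ with $W(y)=W$. By Theorem 3.1 and dominated convergence, the Fourier coefficient of $\bar\sigma_{W,q}$ at $a$ vanishes.

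It follows that $\bar\sigma_{W,q}$ is invariant under translation by $T_W$. Hence $\nu_{W,q}$ is invariant under translation by $T_{\pi W}$. By the definition of $Y_q$, it is also supported on the compact set
$$\mathbb T^d[q!]+B_q+T_{\pi W},$$
where $\mathbb T^d[q!]$ is the group of $q!$-torsion points.

**Step 4. Conclusion.** Fix $(\mathcal O,q)$. The group $\Gamma$ acts isometrically on the compact space
$$\Omega=\mathcal O\times\mathbb T^d[q!]\times B_q,$$
where the two finite factors have the discrete metric. For $\omega=(W,p,v)$, let $m_\omega$ be the Haar probability measure of the coset $p+v+T_{\pi W}$. The map $\omega\mapsto m_\omega$ is continuous and equivariant.

The image of $\nu_{W,q}$ in $\mathbb T^d/T_{\pi W}$ lifts to a measure on $\mathbb T^d[q!]\times B_q$. This image determines $\nu_{W,q}$, by translation invariance. Therefore
$$\nu_{\mathcal O,q}=\int_\Omega m_\omega\,d\rho(\omega)$$
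for some positive measure $\rho$.

The set of all such $\rho$ is compact and convex. It is preserved by $\rho\mapsto\mu*\rho$, because $\nu_{\mathcal O,q}$ is stationary. So it contains a stationary measure, which is invariant by Lemma 2.1(b). Thus $\nu_{\mathcal O,q}$ is invariant, and by (3.3) so is $\nu$.

If $B=0$, each $\Omega$ is finite, which gives the second assertion. If moreover $\Gamma$ is strongly irreducible on $\mathbb Q^d$, each $\pi W$ that occurs is $0$ or $\mathbb R^d$, since its orbit is finite. This gives the last assertion. ∎

**Remark 3.2.** If $\Gamma^+=\mathrm{SL}_d(\mathbb Z)$ with $d\geq 2$, Weyl's equidistribution theorem can replace Theorem 3.1. Take $\Delta=\Gamma$. Let $p:\mathbb Z^s\to\mathrm{SL}_d(\mathbb Z)$ be a product of elementary one-parameter subgroups with Zariski dense image. Replace $\lambda^{*n}$ by the image under $p$ of the uniform measure on $\{1,\dots,n\}^s$.

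By Weyl's theorem, the exponential sums tend to zero unless $a(R_{p(m)}y)-a(y)$ is rational for all $m$. The matrices $p(m)-1$ span $M_d(\mathbb Q)$, so this forces $y\in E_{\mathbb Q}+W_a$. In this case the whole proof is elementary.

## 4. The record construction

**Proposition 4.1.** *Let a countable group $\Gamma$ act by homeomorphisms on a compact metric space $(M,d)$. Let $C\subset M$, and let $r:C\to C$ satisfy $r\circ r=r$. Suppose there are $g_n\in\Gamma$ such that, for both signs,*
$$\sup_{c\in C}d\big(g_n^{\pm1}wc,\,r(c)\big)\to0\qquad\text{for every }w\in\Gamma.\tag{4.1}$$
*For every probability measure $\mu_0$ on $\Gamma$ there is a symmetric probability measure $\mu_1$ of finite entropy such that, for every $0<\theta<1$, the walk with step law $\mu=(1-\theta)\mu_0+\theta\mu_1$ has the following properties.*

*(a) Almost surely, for all $c\in C$, the limit $\xi(c)=\lim_nZ_nc$ exists and equals $\xi(r(c))$.*

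*(b) For every $\varepsilon>0$, there is an event of positive probability on which $d(\xi(c),r(c))\le\varepsilon$ for all $c\in C$.*

*Proof.* Choose finite sets $S_k\ni e$ with $\mu_0(\Gamma\setminus S_k)\le k^{-3}2^{-k}$. We define $a_1,a_2,\ldots$ inductively. Let $F_k$ be the finite set of products of $k^3$ elements of $S_k\cup\{a_j^{\pm1}:j<k\}$. By (4.1) and uniform continuity of the elements of $F_k$, there is $a_k\in\Gamma$ with
$$d\big(ua_k^{\pm1}wc,\ u\,r(c)\big)\le2^{-k}\qquad(u,w\in F_k,\ c\in C).\tag{4.2}$$
Set
$$\mu_1=\sum_{k\ge1}\frac{\delta_{a_k}+\delta_{a_k^{-1}}}{2k(k+1)}.$$
This measure is symmetric and has finite entropy.

Sample each step $h_i$ by first drawing a label $\kappa_i$. With probability $1-\theta$ the label is $0$, and $h_i$ has law $\mu_0$. With probability $\theta/(k(k+1))$ the label is $k\ge1$, and $h_i=a_k^{\pm1}$ with a fair sign. Thus $\mathbb P(\kappa_i\ge k)=\theta/k$ for $k\ge1$.

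Call $k\ge1$ *bad* if one of the following occurs.

1. None of the first $k^3$ labels exceeds $k$.
2. The first two labels that are at least $k$ both equal $k$.
3. For some $i\le k^3$, we have $\kappa_i=0$ and $h_i\notin S_k$.

These events have probabilities at most $e^{-\theta k^3/(k+1)}$, $(k+1)^{-2}$ and $2^{-k}$ respectively. By the Borel–Cantelli lemma, almost surely there is $k_0$ such that no $k\ge k_0$ is bad.

Fix such a sample and such a $k_0$. Let $t_1<t_2<\cdots$ be the times at which the label is at least $k_0$ and exceeds all earlier labels. Put $k_i=\kappa_{t_i}$, and let $t_i\le n<t_{i+1}$. Since $k_i$ is not bad, we have $n<k_i^3$, the label $k_i$ occurs exactly once up to time $n$, and all steps with label $0$ up to time $n$ lie in $S_{k_i}$. Hence
$$Z_n=Z_{t_i-1}\,a_{k_i}^{\pm1}\,w\qquad\text{with }Z_{t_i-1},\,w\in F_{k_i}.$$
Put $y_i(c)=Z_{t_i-1}r(c)$. By (4.2),
$$d(Z_nc,\,y_i(c))\le2^{-k_i}\qquad(t_i\le n<t_{i+1},\ c\in C).\tag{4.3}$$
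Apply this with $n=t_{i+1}-1$ and with $r(c)$ in place of $c$. It gives
$$d(y_{i+1}(c),y_i(c))\le2^{-k_i}.\tag{4.4}$$
So $y_i(c)$ converges, and by (4.3) $Z_nc$ has the same limit. Since $y_i(c)=y_i(r(c))$, this proves (a).

For (b), fix a large integer $k_0$ and condition on $\kappa_1=k_0$. The conditional probability that some $k\ge k_0$ is bad is at most
$$\frac1{k_0+1}+\sum_{k\ge k_0}\Big(e^{-\theta(k^3-1)/(k+1)}+(k+1)^{-2}+2^{-k}\Big),$$
which is less than $1$ for large $k_0$. If no such $k$ is bad, then $t_1=1$ and $y_1(c)=r(c)$. By (4.4), $d(\xi(c),r(c))\le2^{1-k_0}$ for all $c\in C$. ∎

**Corollary 4.2.** *In Proposition 4.1, assume that $\operatorname{supp}\mu_0$ generates $\Gamma$. For each $c\in r(C)$ that is not fixed by $\Gamma$, the law $\nu_c$ of $\xi(c)$ is stationary, ergodic, non-atomic, and singular to every invariant probability measure. Distinct such points give mutually singular measures.*

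*Proof.* We have $\xi(c)=Z_n\xi'$, where $\xi'$ has law $\nu_c$ and is independent of $h_1,\dots,h_n$. So $\nu_c$ is stationary, and $Z_n\nu_c$ is the conditional law of $\xi(c)$ given $h_1,\dots,h_n$. By martingale convergence, $Z_n\nu_c\to\delta_{\xi(c)}$ almost surely. Consequently, for any measure $\rho$,
$$0\le\rho\le\nu_c\quad\Longrightarrow\quad Z_n\rho\to\rho(M)\,\delta_{\xi(c)}\ \text{ almost surely.}\tag{4.5}$$
If $\rho$ is also stationary, taking expectations gives $\rho=\rho(M)\nu_c$. Thus $\nu_c$ is ergodic.

If $\nu_c$ were invariant, (4.5) would make it the Dirac mass at a fixed point. By (b), $c\in\operatorname{supp}\nu_c$, so $c$ would be fixed. Hence $\nu_c$ is not invariant. Its atomic part is stationary, hence a multiple of $\nu_c$, and is invariant by Lemma 2.1(a). So the atomic part is zero.

Let $m$ be an invariant probability measure and put $\rho=m\wedge\nu_c$. Then $Z_n\rho\le m$, and (4.5) gives $m(\{\xi(c)\})\ge\rho(M)$ almost surely. Since $\nu_c$ is non-atomic and $m$ has at most countably many atoms, $\rho=0$.

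Finally, let $c\ne c'$ and put $\rho=\nu_c\wedge\nu_{c'}$. If $\rho\neq0$, then (4.5) gives $\xi(c)=\xi(c')$ almost surely. This contradicts (b). ∎

## 5. Proof of Theorem B

We use two known results. Let $G$, $\Lambda$, $\Gamma$ and $X$ be as in Theorem B, and let $m$ be the Haar probability measure on $X$.

* **Mixing of all orders.** The action on $(X,m)$ is mixing by the Howe–Moore theorem, and hence mixing of all orders by Mozes [M]. That is, if $s_{0,n},\dots,s_{k,n}\in G$ satisfy $s_{i,n}s_{j,n}^{-1}\to\infty$ for all $i\ne j$, then $m\big(\bigcap_is_{i,n}^{-1}U_i\big)\to\prod_im(U_i)$ for all Borel sets $U_i$.
* **Regular elements** (Prasad [P]). The group $\Gamma$ contains an $\mathbb R$-regular element $\gamma$. In particular, $\operatorname{Ad}\gamma$ has an eigenvalue of modulus different from $1$ on each simple ideal of the Lie algebra.

In the next two lemmas we assume that $G$ has trivial centre. The first is a topological analogue of the existence of switching elements in [FHTV].

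**Lemma 5.1.** *There are $g_n\in\Gamma$ such that, in $G$,*
$$g_nwg_n\to\infty\quad\text{for all }w\in\Gamma,$$
$$g_nwg_n^{-1}\to\infty\ \text{ and }\ g_n^{-1}wg_n\to\infty\quad\text{for all }w\in\Gamma\setminus\{e\}.$$

*Proof.* Write $G=\prod_iG_i$ with each $G_i$ simple, and let $\rho_i$ be the adjoint representation on the Lie algebra of $G_i$. It is irreducible and has determinant one. So $\|\rho_i(\gamma^{\pm n})\|\to\infty$. Along a subsequence $\gamma_n$ of the powers of $\gamma$ we have, for every $i$,
$$\frac{\rho_i(\gamma_n)}{\|\rho_i(\gamma_n)\|}\to P_i,\qquad\frac{\rho_i(\gamma_n^{-1})}{\|\rho_i(\gamma_n^{-1})\|}\to Q_i.$$
These limits are nonzero and satisfy $P_iQ_i=Q_iP_i=0$. Their images are therefore nonzero proper subspaces.

Let $h\in G$. Suppose that $\gamma_nh\gamma_n^{-1}$ has a subsequence converging to $k\in G$. The identity $h\gamma_n^{-1}=\gamma_n^{-1}(\gamma_nh\gamma_n^{-1})$ gives $\rho_i(h)Q_i=Q_i\rho_i(k)$. Hence $\rho_i(h)$ preserves $\operatorname{im}Q_i$ for every $i$. Similarly, if $\gamma_n^{-1}h\gamma_n\not\to\infty$, then $\rho_i(h)$ preserves $\operatorname{im}P_i$ for every $i$. Also, if $\gamma_nh\gamma_n\not\to\infty$, then $P_1\rho_1(h)P_1=0$.

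Fix $w\in\Gamma$. If $w\ne e$, fix $i$ with $\rho_i(w)\ne1$. By the previous paragraph, the sequence $a\gamma_nb$ has the required properties for this $w$ provided that:

1. $P_1\rho_1(bwa)P_1\ne0$;
2. if $w\neq e$, then $\rho_i(bwb^{-1})$ does not preserve $\operatorname{im}Q_i$;
3. if $w\neq e$, then $\rho_i(a^{-1}wa)$ does not preserve $\operatorname{im}P_i$.

Each condition defines a Zariski open set of pairs $(a,b)\in G\times G$. The first set is nonempty by irreducibility of $\rho_1$. For the other two, consider the elements of $G_i$ that preserve every translate of a given nonzero proper subspace. They form a closed normal subgroup, which is proper by irreducibility and hence trivial. So these two sets are nonempty as well.

The group $G\times G$ is Zariski irreducible and $\Gamma\times\Gamma$ is Zariski dense in it. Hence, for any finite $F\subset\Gamma$, some $(a,b)\in\Gamma\times\Gamma$ satisfies the conditions for all $w\in F$. Exhaust $\Gamma$ by finite sets and $G$ by compact sets, and choose a diagonal sequence. ∎

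Let $M=X$ if $X$ is compact, and $M=X\cup\{\infty\}$ otherwise. Fix a compatible metric $d$ on $M$.

**Lemma 5.2.** *There are a Cantor set $C_0\subset X$ containing no $\Gamma$-fixed point, and a subsequence of $(g_n)$, such that for every $w\in\Gamma$*
$$\sup_{c\in C_0}d(g_n^{\pm1}wc,\,c)\to0.$$
*If $X$ is not compact, we can also arrange that some $x\in X$ satisfies $g_n^{\pm1}wx\to\infty$ for every $w\in\Gamma$.*

*Proof.* Let $F\subset\Gamma$ be finite. By Lemma 5.1, mixing of all orders applies to the sequences $e$, $g_nw$ and $g_n^{-1}w$, for $w\in F$. Here $g_n\to\infty$ because $g_n^2\to\infty$. So for nonempty open $V,U\subset X$, the open set
$$D_n(V,U,F)=\{y\in V:\ g_nwy\in U\text{ and }g_n^{-1}wy\in U\text{ for all }w\in F\}$$
has measure tending to $m(V)m(U)^{2|F|}>0$. It is therefore nonempty for all large $n$. Taking $U$ and $V$ disjoint shows that the open set of points not fixed by $\Gamma$ is nonempty.

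Let $F_k$ be finite sets increasing to $\Gamma$. We construct families $\mathcal V_k$ of $2^k$ nonempty open sets of diameter at most $1/k$, whose closures are pairwise disjoint compact subsets of $X$ without fixed points. Choose any such $\mathcal V_1$. Given $\mathcal V_k$, choose $n_k>n_{k-1}$ such that $D_{n_k}(V,V,F_k)\neq\varnothing$ for all $V\in\mathcal V_k$. For each $V$, choose two members of $\mathcal V_{k+1}$ with closures in $D_{n_k}(V,V,F_k)$.

The set $C_0=\bigcap_k\bigcup_{V\in\mathcal V_k}\overline V$ is a Cantor set. By construction, $d(g_{n_k}^{\pm1}wc,c)\le1/k$ for all $c\in C_0$ and $w\in F_k$.

If $X$ is not compact, put $U_k=\{y\in X:d(y,\infty)<1/k\}$ and $O_1=X$. At stage $k$, take $n_k$ large enough that $D_{n_k}(O_k,U_k,F_k)$ is also nonempty. Choose a nonempty open set $O_{k+1}$ with compact closure inside it. Any $x\in\bigcap_{k\ge2}\overline{O_k}$ has the required property. ∎

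*Proof of Theorem B.* Suppose first that the centre is trivial. If $X$ is compact, take $C=C_0$ and $r=\mathrm{id}$. Otherwise note that $x\notin C_0$, and take $C=C_0\cup\{x,\infty\}$, with $r$ the identity on $C_0$ and $r(x)=r(\infty)=\infty$. Lemma 5.2 gives (4.1).

Apply Proposition 4.1 and Corollary 4.2. The measures $\nu_c$, for $c\in C_0$, are non-atomic, so they give no mass to $\infty$. This proves assertion 1. In the non-compact case, $Z_nx\to\xi(\infty)=\infty$ almost surely. Since $Z_nx$ has law $\mu^{*n}*\delta_x$, assertion 2 follows.

In general, let $Z(G)$ be the centre and put $X'=G/\Lambda Z(G)$. Apply the two lemmas to $G/Z(G)$, and lift the elements $g_n$ to $\Gamma$. The argument above proves the theorem for the action of $\Gamma$ on $X'$. The map $X\to X'$ is an equivariant finite covering, so assertion 2 passes to $X$.

Each $\nu_c$ has a stationary lift to $X$, obtained by distributing mass uniformly on the fibres. Since $\nu_c$ is ergodic, its stationary lifts form a compact face of the convex set of stationary probability measures on $X$. An extreme point of this face is ergodic. Such lifts inherit non-atomicity and all the singularity properties from their projections. ∎

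As in [A], these counterexamples are dense, while the generic behaviour is the opposite.

**Corollary 5.3.** *In Theorem B, let $G$ be simple. Give the space of probability measures on $\Gamma$ the total variation metric. The measures $\mu$ for which $X$ is $\mu$-stiff form a residual set. The fully supported $\mu$ for which it is not $\mu$-stiff form a dense set.*

*Proof.* Density follows from Theorem B by taking $\mu_0$ fully supported and letting $\theta\to0$.

For $f\in C(M)$, $g\in\Gamma$ and $k\ge1$, consider the set of $\mu$ that admit a stationary probability measure $\nu$ on $M$ with $|\int f\,d(g\nu)-\int f\,d\nu|\ge1/k$. This set is closed, by compactness of the space of probability measures on $M$.

If $\mu$ has finite support generating a Zariski dense subgroup, Haar measure is the only non-atomic stationary probability measure on $X$ [BQ1]. By this and Lemma 2.1(a), our closed set contains no such $\mu$ with $g\in\operatorname{supp}\mu$. These $\mu$ are dense by Lemma 2.3, so the closed set is nowhere dense. Take the union over all $g$ and $k$ and over a countable dense set of $f$. Finally, full support is itself a residual condition. ∎

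## 6. Proofs of Theorems C and D

Let $A=\begin{pmatrix}2&1\\1&1\end{pmatrix}$. Up to sign, the entries of $A^{n}$ and $A^{-n}$ are the Fibonacci numbers $f_{2n-1},f_{2n},f_{2n+1}$. Since $|\alpha f_k-f_{k+1}|=\alpha^{-k}$, we have
$$\alpha A^{\pm n}\in M_2(\mathbb Z)+J_n^\pm\qquad\text{for some matrices with }\|J_n^\pm\|\le4\cdot2^{-n}.\tag{6.1}$$

*Proof of Theorem C.* The orbit of $0$ consists of the points $\alpha v$ with $v\in\mathbb Z^2$. By (6.1), $A^{\pm n}(\alpha v)\to0$ in $\mathbb T^2$. So (4.1) holds with $C=\{0\}$ and $g_n=A^n$. The point $0$ is not fixed by $\Gamma$. Apply Corollary 4.2, with $\mu_0$ symmetric, fully supported and of finite entropy. ∎

This action is the restriction of the linear action of $\mathrm{SL}_2(\mathbb Z)\ltimes\mathbb Z^2<\mathrm{SL}_3(\mathbb Z)$ to $\mathbb T^2\times\{\alpha\}\subset\mathbb T^3$. So in Theorem A, semisimplicity cannot be replaced by generation by unipotent elements.

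*Proof of Theorem D.* In both cases $|\cdot|$ is nonnegative, symmetric and subadditive. We first show that collapsing has linear cost.

> $(*)$ For every neighbourhood $U$ of $z$ there is $c>0$ with the following property. For every $T\ge1$ there is $a\in\Gamma$ with $|a|\le cT$, such that $ua^{\pm1}wx\in U$ whenever $|u|,|w|\le T$.

In case (i), take $a=A^n$. By (6.1), $ua^{\pm1}wx$ is congruent modulo $\mathbb Z^2$ to $uJ_n^\pm we_1$, which has norm at most $4e^{2T}2^{-n}$.

In case (ii), take $a=\operatorname{diag}(2^n,2^{-n})$. The lattice $w\mathbb Z^2$ contains $\operatorname{den}(w)\mathbb Z^2$. So $ua^{\pm1}w\mathbb Z^2$ contains a nonzero vector of length at most $e^{2T}2^{-n}$. Lattices with a sufficiently short nonzero vector lie in $U$.

In both cases $|a|=O(n)$, and it suffices to take $n=O_U(T)$. This proves $(*)$.

For an open neighbourhood $U$ of $z$ and an integer $k\ge1$, let
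$$\mathcal G(U,k)=\Big\{\mu\in\mathcal M_\varphi:\ \frac1N\sum_{n=1}^N(\mu^{*n}*\delta_x)(U)>1-\frac1k\ \text{ for some }N\ge k\Big\}.$$
This set is open, since convolution is continuous in total variation. We show that it is dense.

Finitely supported measures are dense in $\mathcal M_\varphi$. Let $\mu_0$ be one, and choose $\ell\ge1$ with $|g|\le\ell$ on its support. Fix positive integers $s$ and $m$ with
$$\frac1s+\frac{s^2}m<\frac1k.$$
Let $N\ge\max(k,s)$. Choose $a_1,\dots,a_m$ successively by $(*)$, using for $a_j$ the parameter
$$T_j=\ell N+\sum_{i<j}|a_i|.$$
Since $T_{j+1}\le(1+c)T_j$, we have $|a_j|\le c'N$, where $c'=c(1+c)^m\ell$ does not depend on $N$. Put
$$\mu=\Big(1-\frac sN\Big)\mu_0+\frac s{2mN}\sum_{j=1}^m\big(\delta_{a_j}+\delta_{a_j^{-1}}\big).$$
The distance from $\mu$ to $\mu_0$ in $\mathcal M_\varphi$ is at most
$$\frac sN\big(2+\varphi(\ell)+\varphi(c'N)\big).$$
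This tends to $0$ as $N\to\infty$, because $\varphi$ is sublinear.

Label the steps of the $\mu$-walk by $0,1,\dots,m$, according to the summand from which they are drawn. The probability that some positive label occurs twice among the first $N$ steps is at most
$$\binom N2\,m\Big(\frac s{mN}\Big)^2\le\frac{s^2}m.$$
The probability that no positive label occurs by time $n$ is $(1-s/N)^n$.

Suppose that $n\le N$ and neither event occurs. Let $j$ be the largest label up to time $n$. Then $Z_n=ua_j^{\pm1}w$ with $|u|,|w|\le T_j$, so $Z_nx\in U$. Therefore
$$\frac1N\sum_{n=1}^N(\mu^{*n}*\delta_x)(U)\ \ge\ 1-\frac{s^2}m-\frac1N\sum_{n=1}^N\Big(1-\frac sN\Big)^n\ \ge\ 1-\frac{s^2}m-\frac1s.$$
Thus $\mu\in\mathcal G(U,k)$, which proves density.

For each $g\in\Gamma$, the condition $\mu(g)>0$ is also open and dense. Intersect these conditions with the sets $\mathcal G(U,k)$, for all $k$ and for $U$ in a countable neighbourhood base at $z$. Baire's theorem completes the proof. ∎
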